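\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[KP and DS on a cylinder are bi-Hamiltonian]{The Kadomtsev--Petviashvili and Davey--Stewartson equations on a cylinder are bi-Hamiltonian}
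\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the KP-I, KP-II and Davey--Stewartson II equations, periodic in $x$ and decaying in $y$, have infinitely many compatible Poisson structures, a hereditary recursion operator, and an infinite Lenard--Magri sequence. The operators act on ordinary functions of $(x,y)$, not on bilocal ones, and they are entire functions of the field. On the plane, a regular recursion operator for KP is excluded by a theorem of Zakharov and Konopelchenko. For KP-I we also show that, at the zero solution, every regular recursion operator on the cylinder is a function of ours.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We start with the definition of a bi-Hamiltonian equation. Let $\mc M$ be a space of functions with a non-degenerate symmetric bilinear form $\langle\cdot,\cdot\rangle$. For an object $X$ depending on $u\in\mc M$, write $X'[v]$ for its derivative in the direction $v$. A family $J=J(u)$ of linear operators on $\mc M$ is a \emph{Poisson structure} if, for all $f,g,h\in\mc M$,
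\begin{align}
\label{eq:skew}
\langle Jf,g\rangle=-\langle f,Jg\rangle\qquad&\text{(skewadjointness)}\,,\\
\label{eq:jacobi}
\langle J'[Jh]f,g\rangle+\langle J'[Jf]g,h\rangle+\langle J'[Jg]h,f\rangle=0\qquad&\text{(Jacobi identity)}\,.
\end{align}
Then $\{A,B\}=\langle\nabla A,J\nabla B\rangle$ is a Poisson bracket on functionals (see \cite[Ch.~7]{Olv93}). Two Poisson structures are \emph{compatible} if their sum is a Poisson structure. Following Magri \cite{Mag78}, an equation $u_\tau=K(u)$ is \emph{bi-Hamiltonian} if $K=J_0\nabla I_0=J_1\nabla I_1$ for compatible, non-proportional $J_0$ and $J_1$. If $J_0$ is invertible, then $R=J_1J_0^{-1}$ is a \emph{recursion operator}:
\begin{equation}\label{eq:rec}
R'[K]=K'R-RK'\,.
\end{equation}
In other words, $R$ maps solutions of the linearized equation to solutions. Moreover $R$ is \emph{hereditary}, that is, its Nijenhuis torsion vanishes \cite{GD79,FF81}.

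The KdV and non-linear Schr\"odinger equations are the model examples. Their analogues in two space dimensions are the Kadomtsev--Petviashvili (KP) equation
\begin{equation}\label{eq:KP}
u_\tau=u_{xxx}-6uu_x+3\eps^2\partial_x^{-1}u_{yy}\,,
\end{equation}
where $\eps=i$ for KP-I and $\eps=1$ for KP-II, and the Davey--Stewartson (DS) equation. We write DS-II as
\begin{equation}\label{eq:DS}
u_\tau=i\Sigma\big(\Box u+2u\,\Box\Delta^{-1}(pq)\big)\,,\quad
u=\begin{pmatrix}0&q\\p&0\end{pmatrix},\quad
\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\end{equation}
where $\Box=\partial_x^2-\partial_y^2$ and $\Delta=\partial_x^2+\partial_y^2$. Its two real forms are given by $p=\pm\bar q$.

The question whether these equations are bi-Hamiltonian goes back to the early 1980s. Zakharov and Konopelchenko \cite{ZK84} expanded a recursion operator in powers of the field, and showed that the KP equation on the plane has no regular one. The notion was then enlarged. Fokas and Santini \cite{FS86,SF88} found \emph{bilocal} recursion and Hamiltonian operators for KP and DS, which act on functions of one additional space variable (see also \cite{BLP88,Kon88}). These were interpreted in \cite{MMT88} through Nijenhuis manifolds with a group action, and in \cite{DF92} through Hamiltonian theory over a non-commutative ring.

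In the ordinary sense, bi-Hamiltonian structures are known for several related systems. The KP hierarchy has one when it is viewed as a system of infinitely many fields of the single variable $x$ \cite{Dic03}, but this is a different phase space. Some other equations in $2+1$ dimensions have one \cite{OR07,SS08,Sza19}, and there is a Lenard scheme for a periodic lattice version of KP \cite{Wan09}. The Hamiltonian theory of the periodic KP equation itself is developed in \cite{KP98}. As far as we know, no second Poisson structure has been constructed for \eqref{eq:KP} or \eqref{eq:DS}. In view of \cite{ZK84}, bilocal operators are usually regarded as the only available substitute (see e.g.\ the introductions of \cite{SS08,MS12}).

In this paper we show that on the cylinder
$$
(x,y)\in\mb T\times\mb R\,,\qquad \mb T=\mb R/2\pi\mb Z\,,
$$
the question has a positive answer. For KP the result is as follows. Let $u$ and $f$ be rapidly decreasing functions on the cylinder with zero mean in $x$. Solve the linear problem
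\begin{equation}\label{eq:goursat}
F_{xs}+\eps F_y=\big(u(x+s,y)-u(x-s,y)\big)F\,,\qquad F\big|_{s=0}=f\,,
\end{equation}
for a function $F(x,y,s)$ which is periodic in $x$ and tends, for each $s$, to opposite constants as $y\to\pm\infty$. The solution exists and is unique (see Proposition \ref{prop:exist}). Let
\begin{equation}\label{eq:Jintro}
(J_nf)(x,y)=F_x(x+n\pi,y,n\pi)\,,\qquad n\in\mb Z\,.
\end{equation}
Thus $J_0=\partial_x$ is the usual Poisson structure of KP. We prove that all the $J_n$ are Poisson structures, and that they are pairwise compatible and linearly independent (see Theorem \ref{thm:poisson}). We then construct independent functionals $I_n$, in involution for all these structures, such that the KP equation is
\begin{equation}\label{eq:lenardintro}
u_\tau=J_n\nabla I_n\qquad\text{for every }n\in\mb Z\,.
\end{equation}
Consequently $R=J_1\partial_x^{-1}$ is a hereditary recursion operator. The same statements hold for DS-II (see Theorem \ref{thm:main}), and the real forms of all three equations are bi-Hamiltonian over $\mb R$ (see Theorem \ref{thm:real}). We use no scattering theory and no smallness assumption on $u$: the $J_n$ and the $I_n$ are entire functions of the complex field $u$. (For the inverse scattering transform of KP-II on the cylinder, with small data, see \cite{KPFS23}.)

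The proofs take place in the non-commutative algebra generated by functions and shifts in $x$, which is set up in Section \ref{sec:prelim}. In Section \ref{sec:green} we attach to any three solutions of \eqref{eq:goursat} a closed $1$-form on a plane. The compatibility of $J_m$ and $J_n$ says that its integral over a certain hexagon is zero. The same form yields the functionals $I_n$ and their involutivity.

In Section \ref{sec:sharp} we explain why there is no conflict with \cite{ZK84}. For KP-I the operator $R(0)$ multiplies $e^{i(mx+ly)}$ by
\begin{equation}\label{eq:zeta}
\zeta(m,l)=e^{i\pi(m-l/m)}\,.
\end{equation}
Since $m$ is an integer, $\zeta$ takes the same value on any three resonant waves, and the obstruction of \cite{ZK84} disappears. We show that the symbol at $u=0$ of every regular recursion operator is a function of $\zeta$ (see Proposition \ref{prop:sharp}). So the transcendental form of $R$ cannot be avoided.

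For KP-I we work with all Schwartz functions on the cylinder with zero mean in $x$. For KP-II and DS-II the operator $R(0)$ involves an imaginary shift of $y$, and we work with a dense class of Schwartz functions which are entire in $y$. Evolution equations are treated as vector fields on these spaces, and no well-posedness is asserted or used. We make no claim about the torus.

\section{Preliminaries and notation for the algebra of shift operators}\label{sec:prelim}

We treat the three equations together. For KP all functions are complex valued, and for DS-II they take values in complex $2\times2$ matrices. We let
$$
(\eps,\kappa)=(i,0)\ \text{ for KP-I}\,,\qquad (1,1)\ \text{ for KP-II}\,,\qquad (i,1)\ \text{ for DS-II}\,.
$$
A map between Fr\'echet spaces is called smooth if all its iterated directional derivatives exist and are continuous.

\subsection{Function spaces}

For a scalar function $f=\sum_{m\in\mb Z}f_m(y)e^{imx}$, an integer $k\geq2$ and $\rho\geq0$, let
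$$
\|f\|_{k,\rho}=\sum_{m\in\mb Z}(1+|m|)^k\max_{0\leq j\leq k}\ \sup_{|\mathrm{Im}\,y|\leq\rho}(1+|y|)^k\,|\partial_y^jf_m(y)|\,.
$$
For a matrix we add the norms of the entries. If $\kappa=0$, we use only $\rho=0$. If $\kappa=1$, we require the $f_m$ to be entire and we use all $\rho\geq0$. Let $\mc S$ be the Fr\'echet space on which all these norms are finite. It is the Schwartz space of the cylinder if $\kappa=0$, and a dense subspace of it if $\kappa=1$. The norms are invariant under translations in $x$, and $\|fg\|_{k,\rho}\leq C_k\|f\|_{k,\rho}\|g\|_{k,\rho}$. Here and below $C_k$ denotes constants depending only on $k$.

Let $\widehat{\mc S}$ consist of the sums $f+\alpha$, where $f\in\mc S$ and $\alpha$ is a function of $y$ alone with $\alpha_y\in\mc S$. For DS-II we require $\alpha$ to be diagonal. Then $\widehat{\mc S}$ is an algebra in which $\mc S$ is an ideal of finite codimension, and we topologize it as the sum of $\mc S$ and a finite-dimensional space. Each $f\in\widehat{\mc S}$ has constant limits $f(\pm\infty)$ as $y\to\pm\infty$, and all such limits commute with each other. We call $f$ \emph{balanced} if $f(+\infty)=-f(-\infty)$.

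Define commuting operators $\delta,D:\widehat{\mc S}\to\mc S$ by
\begin{equation}\label{eq:deltaD}
\begin{aligned}
&\delta f=f_x\,,&&Df=\eps f_y&&\text{for KP}\,,\\
&\delta f=\tfrac12(\Sigma f-f\Sigma)\,,\quad&&Df=\eps f_y-\tfrac12(\Sigma f_x+f_x\Sigma)\quad&&\text{for DS-II}\,.
\end{aligned}
\end{equation}
The \emph{phase space} is $\mc M=\delta\widehat{\mc S}$. It consists of the elements of $\mc S$ with zero mean in $x$ for KP, and of the off-diagonal elements of $\mc S$ for DS-II. We have $\widehat{\mc S}=\mc M\oplus\ker\delta$, and we write $f=f^\perp+f^\circ$ accordingly. On $\mc M$ we have $D=\eps\partial_y$, and $\delta$ has an inverse ($\partial_x^{-1}$, respectively left multiplication by $\Sigma$) which is bounded in each norm.

\begin{lemma}\label{lem:Dinv}
For each $h\in\mc S\cap\ker\delta$ there is a unique balanced $a\in\ker\delta$ with $Da=h$. We write $a=D^{-1}h$. It depends continuously on $h$, and for $g\in\mc S$ we have
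$$
\|ga\|_{k,\rho}+\|ag\|_{k,\rho}\leq C_k\|g\|_{k,\rho}\|h\|_{k,\rho}\,.
$$
\end{lemma}
\begin{proof}
On the Fourier mode $m=0$ the equation is $\eps\partial_ya_0=h_0$. Its only balanced solution is
$$
a_0(y)=\frac1{2\eps}\int_0^\infty\big(h_0(y-\xi)-h_0(y+\xi)\big)\,d\xi\,.
$$
Since $k\geq2$, this function and its first $k$ derivatives are bounded by $C_k\|h\|_{k,\rho}$ for $|\mathrm{Im}\,y|\leq\rho$. Modes $m\neq0$ occur only for DS-II, where $D$ acts on the two diagonal entries as $i(\partial_y\mp m)$. On decreasing functions this operator is inverted by convolution with a kernel of modulus $e^{-|m\xi|}$ supported on a half-line. The convolution is bounded in each weighted norm, uniformly in $m\neq0$. The estimate follows, and continuity follows from the open mapping theorem.
\end{proof}

The operator $\Box\Delta^{-1}$ in \eqref{eq:DS} is the Fourier multiplier $(m^2-l^2)/(m^2+l^2)$. The operators $\partial_y^2\Delta^{-1}$ and $\partial_x\partial_y\Delta^{-1}$ are defined similarly. They are constants on the mode $m=0$, and on the other modes they are composed of derivatives and the above convolutions. So they preserve $\mc S$.

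\subsection{The shift algebra and its trace}

For $s\in\mb R$ let $\mc A_s$ be a copy of $\widehat{\mc S}$. We make $\mc A=\bigoplus_{s\in\mb R}\mc A_s$ a graded associative algebra by letting
\begin{equation}\label{eq:star}
(f*g)(x,y)=f(x-t,y)\,g(x+s,y)\in\mc A_{s+t}\,,\qquad f\in\mc A_s\,,\ g\in\mc A_t\,.
\end{equation}
If $T_s$ denotes the shift of $x$ by $s$, then $f\in\mc A_s$ stands for the operator $T_sfT_s$, and \eqref{eq:star} is the composition of operators. The bracket $[\cdot,\cdot]$ always denotes the commutator for $*$. We regard $\mc M$ as a subspace of $\mc A_0$.

Both $\delta$ and $\partial_y$ are derivations of $\mc A$. Let $z$ be the constant $1$ in $\mc A_\pi$. It is invertible, and it is central, because $f(x+\pi)=f(x-\pi)$.

For an element $f$ of $\mc A_s$ which lies in $\mc S$, let
$$
\Tr f=\frac1{2\pi}\int_{\mb R}\int_{\mb T}\tr f\,dx\,dy\,.
$$
Clearly $\Tr(z*f)=\Tr f$, and $\Tr\delta g=0$ for all $g\in\widehat{\mc S}$. If $f\in\mc A_s$, $g\in\mc A_t$, and one of them lies in $\mc S$, then
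\begin{equation}\label{eq:tr2}
\Tr(f*g)=\frac1{2\pi}\int_{\mb R}\int_{\mb T}\tr\big(f(x,y)\,g(x+s+t,y)\big)\,dx\,dy\,.
\end{equation}
By periodicity in $x$ it follows that
\begin{equation}\label{eq:cyclic}
\Tr(f*g)=\Tr(g*f)\qquad\text{if }s+t\in\pi\mb Z\,.
\end{equation}
The bilinear form on $\mc M$ is $\langle f,g\rangle=\Tr(f*g)$. Since $\delta$ is a derivation, for $v\in\mc M$ and $a\in\ker\delta$ of any degree we have
\begin{equation}\label{eq:orth}
[v,a]\in\delta\widehat{\mc S}\,,\qquad\Tr(v*a)=0\,.
\end{equation}

\subsection{The bilocal equation}

A \emph{path} is a smooth map $F:\mb R\to\widehat{\mc S}$, where $F(s)$ is regarded as an element of $\mc A_s$. We denote its derivative by $\dot F$. For $u\in\mc M$ let
\begin{equation}\label{eq:E}
\mc EF=\delta\dot F+DF+[u,F]\,.
\end{equation}
This is a path with values in $\mc S$.

\begin{definition}
A \emph{solution} (for the field $u$) is a path $F$ with balanced values such that $\mc EF=0$.
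\end{definition}

For KP the equation $\mc EF=0$ is the one in \eqref{eq:goursat}.

\begin{proposition}\label{prop:exist}
For $u,f\in\mc M$ and $s_0\in\mb R$ there is a unique solution $F$ with $F(s_0)^\perp=f$. Its value $F(s)$ is a smooth function of $(s,s_0,u,f)$, linear in $f$ and entire in $u$. With $\rho'=\rho+\kappa|s-s_0|$ we have
\begin{equation}\label{eq:bound}
\|F(s)^\perp\|_{k,\rho}\leq\exp\big(C_k|s-s_0|(1+\|u\|_{k,\rho'})^2\big)\,\|f\|_{k,\rho'}\,.
\end{equation}
\end{proposition}
\begin{proof}
Write $F=\phi+a$, where $\phi=F^\perp$ and $a=F^\circ$. By \eqref{eq:orth} and Lemma \ref{lem:Dinv}, $F$ is a solution if and only if
\begin{equation}\label{eq:ode}
a=-D^{-1}[u,\phi]^\circ\,,\qquad\dot\phi=-\Lambda\phi+B_s\phi\,,
\end{equation}
where, with $\phi$ regarded as an element of $\mc A_s$,
$$
\Lambda=\eps\,\delta^{-1}\partial_y\,,\qquad
B_s\phi=-\delta^{-1}\big([u,\phi]^\perp-[u,D^{-1}[u,\phi]^\circ]\big)\,.
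$$
The group $e^{-s\Lambda}$ acts by shifts of $y$. For KP it replaces $\phi_m(y)$ by $\phi_m(y+i\eps s/m)$. For DS-II it shifts $y$ by $-is$ in the upper entry and by $is$ in the lower one. These shifts have modulus at most $|s|$, and for KP-I they are real. Together with Lemma \ref{lem:Dinv} this gives
$$
\|e^{-s\Lambda}\phi\|_{k,\rho}\leq e^{k|s|}\|\phi\|_{k,\rho+\kappa|s|}\,,\qquad
\|B_s\phi\|_{k,\rho}\leq C_k(1+\|u\|_{k,\rho})^2\|\phi\|_{k,\rho}\,.
$$
The initial value problem for \eqref{eq:ode} is equivalent to
\begin{equation}\label{eq:duhamel}
\phi(s)=e^{(s_0-s)\Lambda}f+\int_{s_0}^se^{(t-s)\Lambda}B_t\phi(t)\,dt\,.
\end{equation}
We solve it by iteration. In the term with $j$ factors $B$, the time steps have the same sign and add up to $s-s_0$. So its $(k,\rho)$-norm is at most
$$
\frac{e^{k|s-s_0|}}{j!}\Big(C_k|s-s_0|(1+\|u\|_{k,\rho'})^2\Big)^j\|f\|_{k,\rho'}\,.
$$
This gives existence and \eqref{eq:bound}. The same estimate, applied to the $j$-th iterate of the homogeneous equation, gives uniqueness.

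Write $\phi(s)=E(s,s_0)f$. The terms of the series are continuous in $(s,s_0,u,f)$ and polynomial in $u$, and the convergence is locally uniform in each norm. Hence the sum is continuous, and entire in $u$. Smoothness follows by induction from the Cauchy formula in $u$ and the equations $\partial_sE=(B_s-\Lambda)E$ and $\partial_{s_0}E=-E(B_{s_0}-\Lambda)$.
\end{proof}

Since $z$ is central, if $F$ is a solution, then so is
\begin{equation}\label{eq:translate}
s\mapsto z^{-n}*F(s+n\pi)\,,\qquad n\in\mb Z\,.
\end{equation}

\begin{definition}\label{def:J}
For $f\in\mc M$, let $F$ be the solution with $F(0)^\perp=f$. We define $\Psi=\Psi(u):\mc M\to\mc M$ by $\Psi f=z^{-1}*F(\pi)^\perp$.
\end{definition}

By \eqref{eq:translate} and uniqueness, $\Psi$ is invertible and $\Psi^nf=z^{-n}*F(n\pi)^\perp$ for all $n\in\mb Z$. We let
\begin{equation}\label{eq:J}
J_n=\delta\Psi^n\,,\qquad R=J_1J_0^{-1}=\delta\Psi\delta^{-1}\,,\qquad\text{so that}\quad J_nf=z^{-n}*\delta F(n\pi)\,.
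\end{equation}
For KP the algebra $\mc A_0$ is commutative, so $F(0)=f$ by \eqref{eq:ode}, and \eqref{eq:J} is \eqref{eq:Jintro}.

\begin{remark}\label{rem:origin}
The following interpretation is not used in the proofs. Let $L$ be the Lax operator, $\eps\partial_y-\partial_x^2+u$ for KP and $i\partial_y-\Sigma\partial_x+u$ for DS-II. In terms of the operator $X(s)=T_sF(s)T_s$, the equation $\mc EF=0$ reads $\delta\frac{dX}{ds}+[L,X]=0$. So, formally, $\Psi=e^{-\pi N}$, where $N=\delta^{-1}\ad L$ is the ratio of the affine Poisson structure $\ad L$, Dirac reduced with respect to $\ker\delta$, and the constant structure $\delta$. Affine brackets and Dirac reduction are available over non-commutative algebras, see \cite{DSKV15}. The operator $N$ is a bilocal recursion operator of the kind studied in \cite{SF88,BLP88,Kon88}. Conjugation by $e^{ix}$ changes $N$ to $N-2i$ (cf.\ the group action in \cite{MMT88}). Therefore $N$ does not preserve multiplication operators, whereas $e^{-\pi N}$ does.

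For KP, if $L\psi=0$ and $\psi^*$ solves the adjoint equation, then $\psi(x-s,y)\psi^*(x+s,y)$ satisfies $\mc EF=0$. Thus the formal eigenvalues of $\Psi$ are Floquet multipliers in $x$.
\end{remark}

\section{Two-point and three-point identities}\label{sec:green}

In this section $c\in\pi\mb Z$. The paths $F$, $G$, $H$ are evaluated at $r$, $s$, $t$ respectively, unless other arguments are shown.

\subsection{The two-point identity}

\begin{lemma}\label{lem:two}
Let $F$ and $G$ be paths with balanced values. On the line $r+s=c$ we have
$$
\frac{d}{dr}\Tr(\delta F*G)=\Tr(\mc EF*G+F*\mc EG)\,.
$$
\end{lemma}
\begin{proof}
By \eqref{eq:tr2}, the LHS is $\Tr(\delta\dot F*G-\delta F*\dot G)=\Tr(\delta\dot F*G+F*\delta\dot G)$. We check that the other terms of the RHS vanish. Those containing $u$ add up to $\Tr[u,F*G]$, which is zero by \eqref{eq:cyclic}. Those containing $\partial_y$ give $\eps\tr(FG)\big|_{y=-\infty}^{y=+\infty}$, which is zero because both factors are balanced. For DS-II, the terms containing $\partial_x$ form the integral of an $x$-derivative, since $f\mapsto\Sigma f+f\Sigma$ is symmetric for the trace form.
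\end{proof}

\begin{corollary}\label{cor:var}
Let $G$ be a solution, let $F$ be a solution depending smoothly on $u$, and let $v\in\mc M$. On the line $r+s=c$ the function $\Tr(\delta F*G)$ is constant, and
\begin{equation}\label{eq:var}
\frac{d}{dr}\Tr\big(\delta F'[v]*G\big)=-\Tr\big(v*[F,G]\big)\,.
\end{equation}
\end{corollary}
\begin{proof}
The first claim is a special case of Lemma \ref{lem:two}. Differentiating $\mc EF=0$ in $u$ gives $\mc E(F'[v])=-[v,F]$, and $F'[v]$ has balanced values. So \eqref{eq:var} follows from Lemma \ref{lem:two} and \eqref{eq:cyclic}.
\end{proof}

\subsection{The three-point identity}

Let $\Pi_c\subset\mb R^3$ be the plane $r+s+t=c$. To three paths $F,G,H$ we attach the following functions on $\Pi_c$:
\begin{equation}\label{eq:W}
W_1=\Tr(\delta F*[G,H])\,,\quad W_2=\Tr(\delta G*[H,F])\,,\quad W_3=\Tr(\delta H*[F,G])\,.
\end{equation}

\begin{lemma}\label{lem:three}
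For any three paths, balanced or not, we have $W_1+W_2+W_3=0$ and
\begin{equation}\label{eq:div}
(\partial_r-\partial_t)W_1+(\partial_s-\partial_t)W_2
=\Tr\big(\mc EF*[G,H]+\mc EG*[H,F]+\mc EH*[F,G]\big)\,.
\end{equation}
\end{lemma}
\begin{proof}
As in the theory of double brackets \cite{VdB08,DSKV15}, we treat the two cyclic orders of $F,G,H$ separately. On the whole of $\mb R^3$ let
$$
w_1=\Tr(\delta F*G*H)\,,\quad w_2=\Tr(F*\delta G*H)\,,\quad w_3=\Tr(F*G*\delta H)\,.
$$
Their sum is $\Tr\delta(F*G*H)=0$. We claim that on $\Pi_c$
\begin{equation}\label{eq:ordered}
\begin{split}
\partial_rw_1+\partial_sw_2+\partial_tw_3
={}&\Tr(\mc EF*G*H+F*\mc EG*H+F*G*\mc EH)\\
&-\eps\tr(FGH)\big|_{y=-\infty}^{y=+\infty}\,.
\end{split}
\end{equation}
By \eqref{eq:star},
$$
(F*G*H)(x)=F(x-s-t)\,G(x+r-t)\,H(x+r+s)\,.
$$
Let $\xi_j$ and $\delta_j$ denote $\partial_x$ and $\delta$ applied to the $j$-th factor. Under the trace we have $\xi_1+\xi_2+\xi_3=0$. The LHS of \eqref{eq:ordered} consists of the three terms containing $\delta\dot F$, $\delta\dot G$, $\delta\dot H$, which also appear in the RHS, and of $\Tr Y(F*G*H)$, where
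$$
Y=\delta_1(\xi_2+\xi_3)+\delta_2(\xi_3-\xi_1)-\delta_3(\xi_1+\xi_2)\,.
$$
In the RHS, the terms containing $u$ give $\Tr[u,F*G*H]=0$, and those containing $\partial_y$ cancel the boundary term. For KP nothing else remains in the RHS, and $Y=0$ because $\delta_j=\xi_j$.

For DS-II, let $\Sigma_1$ and $\Sigma_2$ denote the insertion of $\Sigma$ after the first and the second factor. Let $\Sigma_0$ denote its insertion before the first factor, which under the trace is the same as after the third. Then $2\delta_1=\Sigma_0-\Sigma_1$, $2\delta_2=\Sigma_1-\Sigma_2$ and $2\delta_3=\Sigma_2-\Sigma_0$. Hence
$$
2Y=\Sigma_0\xi_2+\Sigma_1\xi_3+\Sigma_2\xi_1
=-(\Sigma_0+\Sigma_1)\xi_1-(\Sigma_1+\Sigma_2)\xi_2-(\Sigma_2+\Sigma_0)\xi_3\,.
$$
By \eqref{eq:deltaD}, $Y$ produces exactly the remaining terms of the RHS. This proves \eqref{eq:ordered}.

The LHS of \eqref{eq:ordered} equals $(\partial_r-\partial_t)w_1+(\partial_s-\partial_t)w_2$, so it involves only derivatives along $\Pi_c$. Now subtract the identities obtained by exchanging $(F,r)$ with $(G,s)$. The boundary terms cancel, because the limits at infinity commute. By \eqref{eq:cyclic}, what remains is the statement of the lemma.
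\end{proof}

Since $W_1+W_2+W_3=0$ and $dr+ds+dt=0$ on $\Pi_c$, the following three expressions define the same $1$-form:
\begin{equation}\label{eq:eta}
\eta=W_2\,dr-W_1\,ds=W_3\,ds-W_2\,dt=W_1\,dt-W_3\,dr\,.
\end{equation}

\begin{corollary}\label{cor:closed}
The form $\eta$ is unchanged by permutations of the pairs $(F,r)$, $(G,s)$, $(H,t)$. If $F$, $G$, $H$ are solutions, then $\eta$ is closed.
\end{corollary}
\begin{proof}
Cyclic permutations permute the three expressions \eqref{eq:eta}. The exchange of the first two pairs replaces $(W_1,W_2,r,s)$ by $(-W_2,-W_1,s,r)$, which preserves the first expression. Finally, $d\eta$ is the LHS of \eqref{eq:div} multiplied by $ds\wedge dr$.
\end{proof}

\section{Compatible Poisson structures on the cylinder}

A functional $A:\mc M\to\mb C$ is called \emph{admissible} if $A'[v]=\langle\nabla A,v\rangle$ for a smooth map $\nabla A:\mc M\to\mc M$. The Schouten bracket of two families $J,\tilde J$ of skewadjoint operators is
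$$
[J,\tilde J]_S(f,g,h)=\big\langle J'[\tilde Jh]f+\tilde J'[Jh]f,\,g\big\rangle+\text{cyclic permutations of }f,g,h\,.
$$
Thus \eqref{eq:jacobi} says that $[J,J]_S=0$.

\begin{theorem}\label{thm:poisson}
Let $J_n$ and $R$ be as in \eqref{eq:J}.
\begin{enumerate}[(a)]
\item Each $J_n$ is invertible and skewadjoint. If $A$ and $B$ are admissible, then so is $\{A,B\}_n=\langle\nabla A,J_n\nabla B\rangle$.
\item $[J_n,J_m]_S=0$ for all $m,n\in\mb Z$. Hence every linear combination of the $J_n$ is a Poisson structure.
\item The operator $R$ is hereditary: for all $v,w\in\mc M$,
\begin{equation}\label{eq:torsion}
R'[Rv]w-R'[Rw]v-R\big(R'[v]w-R'[w]v\big)=0\,.
\end{equation}
\item Every non-zero Laurent polynomial in $\Psi(0)$ is injective on $\mc M$. In particular, the $J_n$ are linearly independent.
\end{enumerate}
\end{theorem}
\begin{proof}
Given $f,g,h\in\mc M$, let $F,G,H$ be the solutions with $F(0)^\perp=f$, $G(0)^\perp=g$, $H(0)^\perp=h$.

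Invertibility is clear from \eqref{eq:J}. By Corollary \ref{cor:var} with $c=n\pi$, and by \eqref{eq:orth},
$$
\langle J_nf,g\rangle=\Tr\big(\delta F(n\pi)*G(0)\big)=\Tr\big(\delta F(0)*G(n\pi)\big)=-\langle f,J_ng\rangle\,.
$$
Next, $\delta F(0)=\delta f$ does not depend on $u$. Integrating \eqref{eq:var}, we get
\begin{equation}\label{eq:Jprime}
\langle J_n'[v]f,g\rangle=-\int_0^{n\pi}\Tr\big(v*[F(r),G(n\pi-r)]\big)\,dr=\langle v,\Xi_n(f,g)\rangle\,,
\end{equation}
where $\Xi_n(f,g)=-\int_0^{n\pi}z^{-n}*[F(r),G(n\pi-r)]^\perp dr\in\mc M$ is smooth in $(u,f,g)$. The Hessians $(\nabla A)'$ and $(\nabla B)'$ are symmetric. Hence $\{A,B\}_n$ has the smooth gradient
$$
(\nabla A)'[J_n\nabla B]-(\nabla B)'[J_n\nabla A]+\Xi_n(\nabla B,\nabla A)\,.
$$
This proves (a).

For part (b), consider the form $\eta$ of $F,G,H$ on the plane $\Pi_{(m+n)\pi}$. Let $v=J_mh=z^{-m}*\delta H(m\pi)$ in \eqref{eq:Jprime}. On the line $t=m\pi$ we have $\eta=-W_3\,dr$, so
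$$
\langle J_n'[J_mh]f,g\rangle=-\int_0^{n\pi}W_3(r,n\pi-r,m\pi)\,dr=\int_{\pi(0,n,m)}^{\pi(n,0,m)}\eta\,.
$$
By the symmetry of $\eta$, the other five terms of $[J_n,J_m]_S(f,g,h)$ are integrals of the same form. Their segments are obtained by permuting the coordinates cyclically and by exchanging $m$ with $n$. Omitting the factor $\pi$, the six segments are
$$
\begin{array}{lll}
(0,n,m)\to(n,0,m)\,,&(n,m,0)\to(0,m,n)\,,&(m,0,n)\to(m,n,0)\,,\\[2pt]
(n,0,m)\to(n,m,0)\,,&(0,m,n)\to(m,0,n)\,,&(m,n,0)\to(0,n,m)\,.
\end{array}
$$
Read column by column, they form a closed polygon. By Corollary \ref{cor:closed} the form $\eta$ is closed, hence exact on the plane. So the sum of the six integrals is zero, proving (b).

By (a) we have $\langle Rv,h\rangle=\langle v,\Psi h\rangle$, and each $J_1'[v]$ is skewadjoint. Let $v=\delta f$ and $w=\delta g$, and recall that $J_0'=0$. Pairing the LHS of \eqref{eq:torsion} with $h$, we obtain
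$$
\tfrac12[J_1,J_1]_S(f,g,h)-[J_1,J_0]_S(f,g,\Psi h)\,,
$$
since the term $\langle J_1'[J_1h]f,g\rangle$ occurs in both summands and cancels. So (c) follows from (b).

Finally, $\Psi(0)$ is $e^{-\pi\Lambda}$ followed by the shift of $x$ by $\pi$. For KP it is the Fourier multiplier $(-1)^me^{-\pi\eps l/m}$. For DS-II it acts on the two entries by the multipliers $(-1)^me^{\pm\pi l}$. For each $m$, a non-zero Laurent polynomial in such a symbol vanishes only on a discrete set of $l$. This proves (d).
\end{proof}

\section{Lenard--Magri scheme for the KP and DS equations}

\subsection{A one-parameter family of commuting Hamiltonians}

For $\sigma\in\mb R$ let $e_\sigma\in\mc A_\sigma$ be the constant $1$ for KP, and the constant $\Sigma$ for DS-II. These elements commute with each other and lie in $\ker\delta$. By \eqref{eq:orth} and Proposition \ref{prop:exist}, there is a unique solution $\Gamma_\sigma$ such that
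\begin{equation}\label{eq:seed}
\delta\Gamma_\sigma(\sigma)=[e_\sigma,u]\,.
\end{equation}
We let $\gamma_\sigma=\Gamma_\sigma(0)^\perp\in\mc M$. It is smooth in $(\sigma,u)$, entire in $u$, and zero at $u=0$.

\begin{proposition}\label{prop:ham}
\begin{enumerate}[(a)]
\item We have $\gamma_\sigma=\nabla\mc H_\sigma$, where $\mc H_\sigma(u)=\int_0^1\langle\gamma_\sigma(\lambda u),u\rangle\,d\lambda$.
\item $J_n\nabla\mc H_{\sigma+n\pi}=J_0\nabla\mc H_\sigma$ for all $n\in\mb Z$ and $\sigma\in\mb R$.
\item $\{\mc H_\sigma,\mc H_\nu\}_n=0$ for all $n\in\mb Z$ and $\sigma,\nu\in\mb R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F$, $G$ be solutions, with $f=F(0)^\perp$ and $g=G(0)^\perp$. Let $\eta$ be the form of $F,G,\Gamma_\sigma$ on $\Pi_0$, and let $\chi$ be its primitive vanishing at the origin. We claim that
\begin{equation}\label{eq:hessian}
\langle\gamma_\sigma'[\delta f],\delta g\rangle=\chi(r,s,\sigma)-\Tr\big(\delta F(r)*[G(s),e_\sigma]\big)
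\quad\text{whenever }r+s=-\sigma\,.
\end{equation}
Apply \eqref{eq:var} to the pair $\Gamma_\sigma,G$, with $c=0$ and $v=\delta f$, and integrate from $0$ to $\sigma$. By \eqref{eq:seed} we have $\delta\Gamma_\sigma'[v](\sigma)=[e_\sigma,v]$. We get
$$
\Tr\big([e_\sigma,\delta f]*G(-\sigma)\big)+\langle\gamma_\sigma'[\delta f],\delta g\rangle
=\int_0^\sigma W_1(0,-t,t)\,dt=\chi(0,-\sigma,\sigma)\,.
$$
By \eqref{eq:cyclic}, this is \eqref{eq:hessian} for $r=0$.

It remains to see that the RHS of \eqref{eq:hessian} is constant along the line $t=\sigma$. By \eqref{eq:eta} and \eqref{eq:seed}, on this line
$$
(\partial_r-\partial_s)\chi=-W_3=\Tr\big([u,e_\sigma]*[F,G]\big)\,.
$$
Now apply Lemma \ref{lem:three} to $F$, $G$ and the path $t\mapsto e_t$, for which $\mc Ee_t=[u,e_t]$. The corresponding functions \eqref{eq:W} satisfy $\widetilde W_3=0$ and $\widetilde W_2=-\widetilde W_1$, that is,
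\begin{equation}\label{eq:Wtilde}
\widetilde W_1=\Tr\big(\delta F*[G,e_t]\big)=\Tr\big(\delta G*[F,e_t]\big)\,.
\end{equation}
So \eqref{eq:div} becomes $(\partial_r-\partial_s)\widetilde W_1=\Tr([u,e_t]*[F,G])$. This proves \eqref{eq:hessian}.

By Corollary \ref{cor:closed} and \eqref{eq:Wtilde}, the RHS of \eqref{eq:hessian} is unchanged when $(F,r)$ is exchanged with $(G,s)$. Since $\delta\mc M=\mc M$, the operator $\gamma_\sigma'$ is symmetric. Therefore
$$
\mc H_\sigma'[v]=\int_0^1\frac{d}{d\lambda}\big(\lambda\langle\gamma_\sigma(\lambda u),v\rangle\big)\,d\lambda=\langle\gamma_\sigma(u),v\rangle\,,
$$
proving (a).

Since $e_{\sigma+n\pi}=z^n*e_\sigma$, uniqueness and \eqref{eq:translate} give $\Gamma_\sigma(t)=z^{-n}*\Gamma_{\sigma+n\pi}(t+n\pi)$. Letting $t=0$ we get $\gamma_\sigma=\Psi^n\gamma_{\sigma+n\pi}$, which is (b).

For part (c), take $F=\Gamma_\nu$ and $r=\nu$ in \eqref{eq:hessian}. By \eqref{eq:seed} and \eqref{eq:cyclic}, with $s=-\sigma-\nu$,
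$$
\langle\gamma_\sigma'[\delta\gamma_\nu],\delta g\rangle=\chi(\nu,s,\sigma)-\Tr\big(G(s)*[e_\sigma,[e_\nu,u]]\big)\,.
$$
Here $\chi$ is the primitive of the form of $\Gamma_\nu,G,\Gamma_\sigma$. The first term is symmetric in $\sigma$ and $\nu$ by Corollary \ref{cor:closed}, and the second is symmetric because $e_\sigma$ and $e_\nu$ commute. Hence $\gamma_\sigma'[\delta\gamma_\nu]-\gamma_\nu'[\delta\gamma_\sigma]=0$. This difference is the gradient of $\{\mc H_\sigma,\mc H_\nu\}_0$, which vanishes at $u=0$. So (c) holds for $n=0$. By (b), $\{\mc H_\sigma,\mc H_\nu\}_n=\{\mc H_\sigma,\mc H_{\nu-n\pi}\}_0=0$.
\end{proof}

\subsection{The KP and DS-II equations}

Let $K(u)$ be the RHS of \eqref{eq:KP} or of \eqref{eq:DS}. For $n\in\mb Z$ we define admissible functionals
\begin{equation}\label{eq:In}
I_n=\frac12\,\partial_\sigma^3\mc H_\sigma\Big|_{\sigma=n\pi}\ \text{ for KP}\,,\qquad
I_n=\frac i2\,\partial_\sigma^2\mc H_\sigma\Big|_{\sigma=n\pi}\ \text{ for DS-II}\,.
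\end{equation}

\begin{lemma}\label{lem:taylor}
We have $K=J_0\nabla I_0$.
\end{lemma}
\begin{proof}
We expand $\gamma_\sigma$ at $\sigma=0$. Write $\Gamma_\sigma=\phi+a$ as in \eqref{eq:ode}. By \eqref{eq:duhamel},
\begin{equation}\label{eq:gamma}
\gamma_\sigma=e^{\sigma\Lambda}\phi(\sigma)-\int_0^\sigma e^{s\Lambda}B_s\phi(s)\,ds\,.
\end{equation}
The error terms below hold in every norm, uniformly for $s$ between $0$ and $\sigma$.

For KP, \eqref{eq:seed} gives
$$
\phi(\sigma)=\partial_x^{-1}\big(u(x+\sigma)-u(x-\sigma)\big)=2\sigma u+\tfrac13\sigma^3u_{xx}+O(\sigma^5)\,.
$$
So $\phi(s)=2\sigma u+O(\sigma^2)$. On $\mc A_s$ the operator $[u,\cdot\,]$ is multiplication by $-2su_x+O(s^3)$. Hence $B_s\phi(s)=4s\sigma\,\partial_x^{-1}(uu_x)+O(\sigma^3)$. By \eqref{eq:gamma}, the coefficient of $\sigma^3$ in $\gamma_\sigma$ is
$$
\tfrac13u_{xx}+\eps^2\partial_x^{-2}u_{yy}-2\partial_x^{-1}(uu_x)\,.
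$$
Applying $3\partial_x$ we get the RHS of \eqref{eq:KP}.

For DS-II we have $u\Sigma=-\Sigma u$, $u^2=pq$ and $\Lambda=i\Sigma\partial_y$. By \eqref{eq:seed},
$$
\phi(\sigma)=u(x+\sigma)+u(x-\sigma)=2u+\sigma^2u_{xx}+O(\sigma^4)\,.
$$
The matrix $[u,\phi]=u(x-s)\phi-\phi\,u(x+s)$ is diagonal, so $B_s\phi=-\Sigma[u,a]$. Since $\phi(s)=2u+O(\sigma)$, we have $a=O(\sigma)$. Then \eqref{eq:duhamel} gives $\phi(s)=2u+2i(\sigma-s)\Sigma u_y+O(\sigma^2)$, and therefore
$$
(i\partial_y-\Sigma\partial_x)a=-[u,\phi]=2s(pq)_x+2i(\sigma-s)\Sigma(pq)_y+O(\sigma^2)\,.
$$
The balanced solution is
$$
a=\Sigma\big(2\sigma\partial_y^2\Delta^{-1}-2s\big)(pq)-2i\sigma\,\partial_x\partial_y\Delta^{-1}(pq)+O(\sigma^2)\,.
$$
The second term is scalar, so $B_s\phi(s)=2u\,(2\sigma\partial_y^2\Delta^{-1}-2s)(pq)+O(\sigma^2)$. Its integral from $0$ to $\sigma$ is $-2\sigma^2u\,\Box\Delta^{-1}(pq)+O(\sigma^3)$. Since $\Lambda^2=-\partial_y^2$, the coefficient of $\sigma^2$ in \eqref{eq:gamma} is
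$$
\Box u+2u\,\Box\Delta^{-1}(pq)\,.
$$
Applying $i\delta$ we get the RHS of \eqref{eq:DS}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $u_\tau=K(u)$ be the KP-I, KP-II or DS-II equation on $\mc M$.
\begin{enumerate}[(a)]
\item It is Hamiltonian for each of the compatible Poisson structures $J_n$:
$$
K=J_n\nabla I_n\,,\qquad n\in\mb Z\,.
$$
More generally, the Lenard--Magri relations $J_n\nabla I_{m+n}=J_0\nabla I_m$ hold for all $m,n\in\mb Z$.
\item The functionals $I_m$ and $\mc H_\sigma$ are integrals of motion, and they are in involution with respect to every $J_n$.
\item Any finite number of the $I_m$ have linearly independent gradients at some point of $\mc M$.
\item $R$ is a hereditary recursion operator for this equation.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (a) and (b) are obtained by differentiating Proposition \ref{prop:ham}(b),(c) in $\sigma$ and $\nu$, and using Lemma \ref{lem:taylor}.

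By (a), $\nabla I_m=\Psi^{-m}\nabla I_0$. Its linear part at $u=0$ is $\Psi(0)^{-m}Au$, where $A=\partial_x^2+3\Lambda^2$ for KP and $A=i\Box$ for DS-II. Fix $u\neq0$. Then $Au\neq0$, so these linear parts are linearly independent by Theorem \ref{thm:poisson}(d). Hence any finite number of the vectors $\nabla I_m(\lambda u)$ are independent for small $\lambda\neq0$. This proves (c).

The operator $K'=\delta(\nabla I_0)'$ has the adjoint $K'^*=-(\nabla I_0)'\delta$, so $\delta K'^*=-K'\delta$. Since $K=J_1\nabla I_1$, the Jacobi identity of $\{\cdot,\cdot\}_1$ for $I_1$ and two linear functionals reads
$$
J_1'[K]=K'J_1+J_1K'^*\,.
$$
Substituting $J_1=R\delta$ we get \eqref{eq:rec}. Together with Theorem \ref{thm:poisson}(c), this proves (d).
\end{proof}

\subsection{Real forms}

For $f\in\widehat{\mc S}$ let $\bar f(x,y)=\overline{f(x,\bar y)}$, the conjugation being taken entrywise.

\begin{theorem}\label{thm:real}
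\begin{enumerate}[(a)]
\item For KP-II, all $J_n$ and $I_n$ are real on the real subspace of $\mc M$.
\item For DS-II, all $iJ_n$ and $-iI_n$ are real on each of the two real subspaces $\mc M_\pm=\{p=\pm\bar q\}$.
\item For KP-I, let $\varphi(w)=\sum_{n\in\mb Z}c_nw^n$ be holomorphic on $\mb C\setminus\{0\}$. Then $J_\varphi=\sum_nc_nJ_n$ is a Poisson structure, and any two of these are compatible. If $\varphi$ has no zeros, then $K=J_\varphi\nabla I_\varphi$ for an admissible functional $I_\varphi$. If moreover $\varphi$ is real on the unit circle, then $J_\varphi$ and $I_\varphi$ are real on the real subspace of $\mc M$.
\end{enumerate}
In particular, all these real equations are bi-Hamiltonian over $\mb R$. For KP-I one can take $\varphi=1$ and $\varphi=\exp(w+w^{-1})$.
\end{theorem}
\begin{proof}
For KP-II and real $u$, equations \eqref{eq:E} and \eqref{eq:seed} have real coefficients, so (a) follows by uniqueness.

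For DS-II let $\theta f=C\bar fC^{-1}$, where $C=\left(\begin{smallmatrix}0&1\\ \mp1&0\end{smallmatrix}\right)$. This is an antilinear automorphism of $\mc A$ with $\theta\Sigma=-\Sigma$, and $\mc M_\pm=\{u\in\mc M\mid\theta u=-u\}$. The form $\langle\cdot,\cdot\rangle$ is real on $\mc M_\pm$. For $u\in\mc M_\pm$ the map $\theta$ anticommutes with $\delta$, $D$ and $[u,\cdot\,]$. So it preserves solutions, and commutes with $\Psi$ and with $iJ_n$. Since $\Gamma_\sigma(\sigma)^\perp=u(x+\sigma)+u(x-\sigma)$ lies in $\mc M_\pm$, so does $\gamma_\sigma$. Hence $\mc H_\sigma$ is real, and (b) follows from \eqref{eq:In}.

For KP-I we have $\kappa=0$. By \eqref{eq:bound}, in each norm $\|\cdot\|_{k,0}$ the operator $\Psi^n$ is bounded by $\exp\big(C_k|n|(1+\|u\|_{k,0})^2\big)$. By the Cauchy formula and Lemma \ref{lem:Dinv}, there are also locally uniform exponential bounds in $n$ for the derivatives of $\Psi^n$ in $u$, for $\Xi_n$ in \eqref{eq:Jprime}, and for $\nabla I_n=\Psi^{-n}\nabla I_0$. The $c_n$ decrease faster than any exponential. So $\varphi(\Psi)=\sum_nc_n\Psi^n$ converges and is multiplicative in $\varphi$, and Theorem \ref{thm:poisson}(a),(b) extends to $J_\varphi=\delta\varphi(\Psi)$ term by term.

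If $1/\varphi=\sum_nd_nw^n$ is holomorphic on $\mb C\setminus\{0\}$, let $I_\varphi=\sum_nd_nI_{-n}$. Then $\nabla I_\varphi=\varphi(\Psi)^{-1}\nabla I_0$, so $J_\varphi\nabla I_\varphi=K$. Finally, let $u$ be real. If $F$ is a solution, then so is $s\mapsto\overline{F(-s)}$, as one sees from \eqref{eq:goursat} with $\eps=i$. Hence $\overline{\Psi f}=\Psi^{-1}\bar f$. Therefore $\varphi(\Psi)$ is real when $c_{-n}=\bar c_n$, that is, when $\varphi$ is real on the unit circle. Since $\nabla I_0$ is real and $I_\varphi(0)=0$, this proves (c).
\end{proof}

\section{Regular recursion operators for the KP-I equation}\label{sec:sharp}

In this section we consider KP-I, and we apply to the cylinder the resonance argument of \cite{ZK84}. Wave vectors are denoted by $\bk=(m,l)$, with $m\in\mb Z\setminus\{0\}$ and $l\in\mb R$.

\begin{definition}
Let $Q(u)$ be a smooth family of operators on $\mc M$, defined near $u=0$. We call it \emph{regular} (to first order) if the following two conditions hold:
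\begin{enumerate}[(i)]
\item $Q(0)$ is a Fourier multiplier with a continuous symbol $Q_0(\bk)$;
\item $(v,w)\mapsto Q'(0)[v]w$ is a bilinear Fourier multiplier with a locally bounded symbol $Q_1(\bk_1,\bk_2)$, normalized so that the symbol $1$ corresponds to $(vw)^\perp$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:regular}
For $Q=R^n$ we have $Q_0=\zeta^n$, where $\zeta$ is given by \eqref{eq:zeta}. The first iterate of \eqref{eq:duhamel} gives
$$
Q_1(\bk_1,\bk_2)=\frac{2\,\zeta(\bk_1+\bk_2)^n}{m_2}\int_0^{n\pi}e^{i\beta s}\sin(m_1s)\,ds\,,\qquad
\beta=\frac{l_1+l_2}{m_1+m_2}-\frac{l_2}{m_2}\,.
$$
So $|Q_1|\leq2\pi|n|$. Hence, for each $\varphi$ holomorphic on $\mb C\setminus\{0\}$, the operator $\varphi(R)$ is a regular recursion operator with $Q_0=\varphi(\zeta)$.
\end{example}

\begin{proposition}\label{prop:sharp}
If $Q$ is a regular recursion operator for the KP-I equation on the cylinder, then $Q_0=\varphi(\zeta)$ for a continuous function $\varphi$ on the unit circle. In particular, $Q_0$ is not a rational function of $(m,l)$ unless it is constant.
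\end{proposition}
\begin{proof}
We have $K'w=i\Omega w-6(uw)_x$, where $\Omega$ is the multiplier $-m^3-3l^2/m$. Differentiate the identity $Q'[K]=K'Q-QK'$ at $u=0$. For $m_1$, $m_2$, $m_1+m_2$ all non-zero, and almost all $l_1,l_2$, we get
$$
\big(\Omega(\bk_1)+\Omega(\bk_2)-\Omega(\bk_1+\bk_2)\big)Q_1(\bk_1,\bk_2)
=6(m_1+m_2)\big(Q_0(\bk_1+\bk_2)-Q_0(\bk_2)\big)\,.
$$
Call $\bk_1,\bk_2$ resonant if the first factor vanishes. Since $Q_1$ is locally bounded and $Q_0$ is continuous, the RHS vanishes at every resonant pair. The resonance condition is symmetric, so for such a pair
\begin{equation}\label{eq:res}
Q_0(\bk_1)=Q_0(\bk_2)=Q_0(\bk_1+\bk_2)\,.
\end{equation}
We use the parametrization of \cite{ZS80}. Each wave vector has a unique representation
$$
\bk(\lambda,\mu)=(\lambda-\mu,\ \mu^2-\lambda^2)\,,\qquad\lambda,\mu\in\mb R\,,\quad\lambda-\mu\in\mb Z\setminus\{0\}\,.
$$
In these coordinates $\Omega=-4(\lambda^3-\mu^3)$ and $\zeta=e^{2\pi i\lambda}$. If $\lambda,\mu,\nu$ are distinct and congruent modulo $\mb Z$, then $\bk(\lambda,\mu)$ and $\bk(\mu,\nu)$ are resonant, and their sum is $\bk(\lambda,\nu)$. So \eqref{eq:res} gives
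$$
Q_0(\bk(\lambda,\mu))=Q_0(\bk(\lambda,\nu))=Q_0(\bk(\mu,\nu))\,.
$$
By the first equality $Q_0$ depends only on $\lambda$, and by the second it has period $1$ in $\lambda$. Hence $Q_0=\varphi(\zeta)$. For fixed $m$ this function is periodic in $l$, so it is rational only if $\varphi$ is constant.
\end{proof}

\begin{remark}
On the plane $m$ is an arbitrary non-zero real number, so there is no congruence condition on $\lambda,\mu,\nu$. The same proof then shows that $Q_0$ is constant, which is the obstruction of \cite{ZK84}. On the cylinder the resonances link only those waves for which $\lambda$ lies in a single coset of $\mb Z$, and the symbol \eqref{eq:zeta} of $R(0)$ labels these cosets.
\end{remark}

\begin{thebibliography}{DSKV15}

\bibitem[BLP88]{BLP88} M.~Boiti, J.~Leon, F.~Pempinelli, \emph{Canonical and noncanonical recursion operators in multidimensions}, Stud. Appl. Math. \textbf{78} (1988), 1--19.

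\bibitem[DSKV15]{DSKV15} A.~De Sole, V.~G.~Kac, D.~Valeri, \emph{Double Poisson vertex algebras and non-commutative Hamiltonian equations}, Adv. Math. \textbf{281} (2015), 1025--1099.

\bibitem[Dic03]{Dic03} L.~A.~Dickey, \emph{Soliton equations and Hamiltonian systems}, 2nd ed., World Scientific, 2003.

\bibitem[DF92]{DF92} I.~Ya.~Dorfman, A.~S.~Fokas, \emph{Hamiltonian theory over noncommutative rings and integrability in multidimensions}, J. Math. Phys. \textbf{33} (1992), 2504--2514.

\bibitem[FS86]{FS86} A.~S.~Fokas, P.~M.~Santini, \emph{The recursion operator of the Kadomtsev--Petviashvili equation and the squared eigenfunctions of the Schr\"odinger operator}, Stud. Appl. Math. \textbf{75} (1986), 179--185.

\bibitem[FF81]{FF81} B.~Fuchssteiner, A.~S.~Fokas, \emph{Symplectic structures, their B\"acklund transformations and hereditary symmetries}, Physica D \textbf{4} (1981), 47--66.

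\bibitem[GD79]{GD79} I.~M.~Gelfand, I.~Ya.~Dorfman, \emph{Hamiltonian operators and algebraic structures related to them}, Funct. Anal. Appl. \textbf{13} (1979), 248--262.

\bibitem[KPFS23]{KPFS23} P.~Kalamvokas, V.~G.~Papageorgiou, A.~S.~Fokas, L.-Y.~Sung, \emph{A semi-periodic initial-value problem for the Kadomtsev--Petviashvili II equation}, arXiv:2303.10745.

\bibitem[Kon88]{Kon88} B.~G.~Konopelchenko, \emph{Recursion and group structures of the integrable equations in $1+1$ and $1+2$ dimensions. Bilocal approach}, Inverse Problems \textbf{4} (1988), 785--814.

\bibitem[KP98]{KP98} I.~M.~Krichever, D.~H.~Phong, \emph{Symplectic forms in the theory of solitons}, Surveys in Differential Geometry IV, International Press, 1998; arXiv:hep-th/9708170.

\bibitem[Mag78]{Mag78} F.~Magri, \emph{A simple model of the integrable Hamiltonian equation}, J. Math. Phys. \textbf{19} (1978), 1156--1162.

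\bibitem[MMT88]{MMT88} F.~Magri, C.~Morosi, G.~Tondo, \emph{Nijenhuis $G$-manifolds and Lenard bicomplexes: a new approach to KP systems}, Comm. Math. Phys. \textbf{115} (1988), 457--475.

\bibitem[MS12]{MS12} M.~Marvan, A.~Sergyeyev, \emph{Recursion operators for dispersionless integrable systems in any dimension}, Inverse Problems \textbf{28} (2012), 025011; arXiv:1107.0784.

\bibitem[Olv93]{Olv93} P.~J.~Olver, \emph{Applications of Lie groups to differential equations}, 2nd ed., Springer, 1993.

\bibitem[OR07]{OR07} V.~Ovsienko, C.~Roger, \emph{Looped cotangent Virasoro algebra and non-linear integrable systems in dimension $2+1$}, Comm. Math. Phys. \textbf{273} (2007), 357--378.

\bibitem[SF88]{SF88} P.~M.~Santini, A.~S.~Fokas, \emph{Recursion operators and bi-Hamiltonian structures in multidimensions. I, II}, Comm. Math. Phys. \textbf{115} (1988), 375--419, and \textbf{116} (1988), 449--474.

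\bibitem[SS08]{SS08} A.~Sergyeyev, B.~M.~Szablikowski, \emph{Central extensions of cotangent universal hierarchy: $(2+1)$-dimensional bi-Hamiltonian systems}, Phys. Lett. A \textbf{372} (2008), 7016--7023; arXiv:0807.1294.

\bibitem[Sza19]{Sza19} B.~M.~Szablikowski, \emph{Bi-Hamiltonian systems in $(2+1)$ and higher dimensions defined by Novikov algebras}, SIGMA \textbf{15} (2019), 094.

\bibitem[VdB08]{VdB08} M.~Van den Bergh, \emph{Double Poisson algebras}, Trans. Amer. Math. Soc. \textbf{360} (2008), 5711--5769.

\bibitem[Wan09]{Wan09} J.~P.~Wang, \emph{Lenard scheme for two-dimensional periodic Volterra chain}, J. Math. Phys. \textbf{50} (2009), 023506; arXiv:0809.3899.

\bibitem[ZK84]{ZK84} V.~E.~Zakharov, B.~G.~Konopelchenko, \emph{On the theory of recursion operator}, Comm. Math. Phys. \textbf{94} (1984), 483--509.

\bibitem[ZS80]{ZS80} V.~E.~Zakharov, E.~I.~Schulman, \emph{Degenerative dispersion laws, motion invariants and kinetic equations}, Physica D \textbf{1} (1980), 192--202.

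\end{thebibliography}

\end{document}
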